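\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\bfA}{\mathbf A}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\liep}{\mathfrak p}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\sub}{\mathrm{sub}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Oo}{O}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
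\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Non-rationality of cuspidal coherent cohomology]{Galois conjugates of cusp forms and\\ the non-rationality of\\ cuspidal coherent cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that cuspidality is not a rational condition on the coherent cohomology of Shimura varieties. Over every totally real field $F\neq\QQ$ we construct a cuspidal representation of $\Sp_8$ which contributes to coherent cohomology and has a Galois conjugate that is not nearly equivalent to any cuspidal representation. Thus Clozel's conjecture on conjugates of algebraic cuspidal representations of $\GL(n)$ does not extend to split reductive groups. For orthogonal groups over every real quadratic field we prove that cuspidal coherent cohomology need not even be defined over $\Qb$. The obstruction is a quotient of logarithms of units. Both results are unconditional.
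\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section*{Introduction}

Rational structures on spaces of cusp forms are usually imported from cohomology. Two theories are available for this purpose: the Betti cohomology of locally symmetric spaces, and the coherent cohomology of automorphic vector bundles on Shimura varieties. In both of them one has subspaces
\[
H^\bullet_{\cusp}\;\subseteq\;H^\bullet_{!}\;\subseteq\;H^\bullet_{(2)},
\]
consisting of the classes of cusp forms, the classes which vanish at the boundary, and the classes of square integrable harmonic forms. Only the middle term is defined algebraically. This leaves two questions.
\begin{itemize}
\item[(Q1)] If a system of Hecke eigenvalues occurs in $H^\bullet_{\cusp}$, do its conjugates under $\Aut(\CC)$ belong to cusp forms?
\item[(Q2)] Is the subspace $H^\bullet_{\cusp}$ defined over $\Qb$?
\end{itemize}

In Betti cohomology both answers are positive for $\GL(n)$, by Clozel \cite{Clo}, and for coefficients of regular highest weight, cf.\ \cite{LS}. In coherent cohomology they are positive in degree $0$, and Blasius, Harris and Ramakrishnan \cite{BHR} studied Galois conjugation for discrete series and their non-degenerate limits. Clozel conjectured that $\Aut(\CC)$ permutes all algebraic cuspidal representations of $\GL(n)$, regular or not. Conjectures on Galois twists of cusp forms on general groups were put forward by Januszewski in \cite{Jan18}. In \cite[\S5.1]{Jan24} he singles out (Q2) as the obstacle to constructing global integral structures on cusp forms for arbitrary groups and weights.

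We show that in coherent cohomology both questions have a negative answer.

Theorem \ref{thm:A} concerns (Q1). Let $F$ be totally real and let $\sigma\in\Aut(\CC)$ move one of its real embeddings. We construct a cuspidal representation $\pi$ of $\Sp_8(\bfA_F)$ which contributes to $H^2$ of a Hilbert--Siegel modular variety, such that {\em no} cuspidal representation has the $\sigma$-conjugate Satake parameters at almost all places. No restriction is placed on the level or on the archimedean components of the competing representation. Since $\pi$ is algebraic in both senses of \cite{BG}, the analogue of Clozel's conjecture fails for a split group, even up to near equivalence.

The representation $\pi$ is a theta lift from $\Oo(4)$, made cuspidal by a sign character at one place. This device is due to Howe and Piatetski-Shapiro \cite{HPS}. Our observation is that $\sigma$ permutes the weights among the real places but does not move the signs of the discriminant. The coincidence of weight and sign which forces cuspidality can therefore be destroyed.

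Theorem \ref{thm:B} concerns (Q2). Let $F$ be real quadratic and let $n\geq6$ be even. On a Shimura variety $X$ for $\SO(n,2)$ over $F$ we consider a square root $\cL$ of the canonical bundle, and we prove that $H^n_{\cusp}(\cL)$ is not defined over $\Qb$. The variety $X$ contains Shimura subvarieties of half its dimension, attached to $\QQ$-forms of the quadratic space. If cuspidal cohomology were defined over $\Qb$, the cuspidal parts of their self-intersection numbers would be algebraic. For two such subvarieties and a suitable system of Hecke eigenvalues we show that the product of these numbers is a non-zero algebraic multiple of
\[
\left(\frac{L(1,\Ad\rho\otimes\chi_F)}{L(1,\Ad\rho)}\right)^{2},
\]
where $\rho$ is a tetrahedral Artin representation. This number is transcendental by the Gelfond--Schneider theorem.

The second example was suggested by the motivic action conjectures of Prasanna--Venkatesh \cite{PV} and Harris--Venkatesh \cite{HV}, in the form given to them by Horawa \cite{Hor} and Oh \cite{Oh}. The closest earlier work is \cite{Hor}. Horawa predicts that logarithms of units mix the partial conjugates of a Hilbert modular form of weight one, and he tests this numerically by restriction to the diagonal. All classes in his setting are cuspidal. We use the theta lift of Oda \cite{Oda} to pass to a setting where cuspidality depends on the archimedean component. None of these conjectures is assumed.

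Both examples have singular infinitesimal character. They do not decide the two questions for Betti cohomology, which is the setting of \cite{Jan24}.

\subsection*{Outline of the paper}

Section \ref{sec:prelim} collects the results from the literature which we use. Section \ref{sec:A} contains the example on $\Sp_8$, and the later sections do not depend on it. In section \ref{sec:weightone} we determine the cuspidal cohomology of $\SO(n,2)$ attached to a form of weight one. Section \ref{sec:periods} is devoted to its periods, and section \ref{sec:B} deduces that it is not defined over $\Qb$.

\section*{Notation}

The field $F$ is totally real, $\bfA_F$ is its ring of ad\`eles, and $q_v$ is the cardinality of the residue field at $v$. For a group $G$ over $F$ we put $[G]=G(F)\backslash G(\bfA_F)$. Additive characters $\psi$ are obtained by composing the trace with the character of $\QQ\backslash\bfA_\QQ$ which is $e^{2\pi ix}$ at infinity. For $a,b\in\CC^\times$ we write $a\sim b$ if $a/b\in\Qb$. Cuspidal representations are irreducible.

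For a quadratic space $V$ of dimension $2r$ we let $\chi_V$ be the quadratic character attached to $(-1)^r\det V$. If $\pi$ is an automorphic representation of a classical group, $c(\pi)$ denotes the family of its Satake parameters in the standard representation, up to finitely many places. Hecke characters and Artin representations define such families as well. We put $[2j+1]=|\cdot|^{j}\oplus|\cdot|^{j-1}\oplus\cdots\oplus|\cdot|^{-j}$. The trivial representation of $\SO(V)$ has family $[2r-1]\oplus\chi_V$. The symbol $\Ad$ denotes the three-dimensional adjoint representation of $\GL(2)$.

\section{Coherent cohomology and theta lifts}\label{sec:prelim}

\subsection{Cuspidal coherent cohomology}

Let $X=G(\QQ)\backslash G(\bfA_\QQ)/K_\infty K_f$ be a Shimura variety of neat level, and let $\liep^-$ be the antiholomorphic tangent space. For an irreducible representation $\kappa$ of $K_\infty$ let $\cE$ be the automorphic vector bundle whose sections are the holomorphic forms of $K_\infty$-type $\kappa$. It has a canonical and a subcanonical extension to a smooth toroidal compactification. Interior cohomology is the image of $H^q(\cE^\sub)\to H^q(\cE^\can)$. We use the following results of Harris, cf.\ \cite{Har89} and \cite[\S\S2--5]{Har90}.

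\begin{itemize}
\item[(C1)] The spaces $H^q(\cE^\sub)$ and $H^q(\cE^\can)$ carry $\Qb$-structures. Hecke operators, cup products and pullbacks to Shimura subvarieties respect them. An automorphism $\sigma$ of $\CC$ over the reflex field induces $\sigma$-linear Hecke equivariant isomorphisms onto the cohomology of the conjugate bundle ${}^\sigma\cE$.
\item[(C2)] The cohomology of $\cE^\sub$ is computed by rapidly decreasing Dolbeault forms. The trace map of Serre duality is $(2\pi i)^{-\dim X}\int_X$.
\item[(C3)] The harmonic cusp forms are given by
\[
H^q_\cusp(\cE)=\bigoplus_\pi\Hom_{K_\infty}\bigl(\kappa\otimes\textstyle\bigwedge^q\liep^-,\pi^{K_f}\bigr).
\]
Here $\pi$ runs through those summands of the cuspidal spectrum which have the infinitesimal character of the lowest weight module of type $\kappa$. This space injects into both $H^q(\cE^\sub)$ and $H^q(\cE^\can)$.
\item[(C4)] Interior classes are represented by square integrable harmonic forms.
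\end{itemize}

The coefficients of the characteristic polynomial of the Satake parameter define Hecke operators. For a family $c$ and a finite-dimensional Hecke module $H$, we let $H[c]$ be the subspace on which these operators have the generalized eigenvalues prescribed by $c$ at almost all places.

\subsection{Theta lifts}

Consider the dual pair $(\Oo(V),\Sp_{2m})$ over $F$ with $\dim V=2r$. We write $\omega$ for the Weil representation, and $\theta(f,\varphi)$ for the integral of a cusp form $f$ on either group against the theta kernel of the Schwartz function $\varphi$. A {\em sign character} of $\Oo(V)(\bfA_F)$ is a product of local determinants over an even number of places. In the following statements lifts are taken of cuspidal representations.

\begin{itemize}
\item[(T1)] (Rallis \cite{Ral84}.) A lift is cuspidal if and only if the lift to the preceding member of the Witt tower vanishes.
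\item[(T2)] (M\oe glin \cite{Moe}.) If the lift $\theta(\pi)$ of $\pi$, in either direction, is non-zero and cuspidal, then it is irreducible, and the lift of $\overline{\theta(\pi)}$ back to the first group is $\overline\pi$.
\item[(T3)] (Rallis \cite{Ral82}, Przebinda \cite{Prz}.) If cuspidal representations $\tau$ of $\Oo(V)$ and $\pi$ of $\Sp_{2m}$ correspond, then
\begin{align*}
\chi_V\,c(\pi)&=c(\tau)\oplus[2m-2r+1]&&(m\geq r),\\
c(\tau)&=\chi_V\,c(\pi)\oplus[2r-2m-1]&&(m<r).
\end{align*}
The infinitesimal character on the larger group arises from the other one by appending $(m-r,\dots,1)$, respectively $(r-m-1,\dots,0)$.
\item[(T4)] (Kudla--Rallis \cite[Theorem 7.2.5]{KR94}.) Let $\pi$ be cuspidal on $\Sp_{2m}$ and $\chi$ quadratic. If $L^S(s,\pi\otimes\chi)$ has a pole at an integer $s_0\geq1$, then $\pi$ has a non-zero lift to some $\Oo(V)$ with $\dim V=2m+2-2s_0$ and $\chi_V=\chi$.
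\item[(T5)] (M\oe glin \cite{Moe}, Ginzburg--Jiang--Soudry \cite[Theorem 1.1]{GJS}.) Let $\tau$ be cuspidal on $\Oo(V)$. If $L^S(s,\tau)$ has a pole at $r-j>0$, with an integer $j\geq0$, then a twist of $\tau$ by a sign character has a non-zero lift to $\Sp_{2j}$.
\end{itemize}

We also need two facts about $\SL(2)$.

\begin{itemize}
\item[(S)] Every cuspidal representation of $\SL_2$, or of an inner form, consists of restrictions of forms in a cuspidal representation of the corresponding form of $\GL_2$ \cite{LL}. Two cuspidal representations of $\GL_2$ with the same adjoint Satake parameters at almost all places are twists of each other \cite[Theorem 4.1.2]{Ram}.
\end{itemize}

\section{Galois conjugates of cusp forms on $\Sp_8$}\label{sec:A}

\subsection{Setup}

Let $v_1\neq v_2$ be real embeddings of $F$, and let $\sigma\in\Aut(\CC)$ satisfy $\sigma\circ v_1=v_2$. Fix a Hilbert newform $g$ with trivial central character, of weight $2$ at $v_1$ and of weight $4$ at the other real places. Its conjugate $g'={}^\sigma g$ has the same level, weight $2$ at $v_2$, and weight $4$ elsewhere \cite[\S2]{Shi}.

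Choose $\delta\in F^\times$ which is negative at $v_2$, positive at the other real places, and a non-square at all places dividing $2$ or the level of $g$. Put $E=F(\sqrt\delta)$ and let $\chi$ be the character of $E/F$. The base changes $g_E$ and $g'_E$ are cuspidal. Indeed $v_1$ splits in $E$, so a form induced from $E$ is a principal series at $v_1$.

We consider the Hilbert--Siegel variety of genus $4$ attached to the group of symplectic similitudes with rational multiplier. Its reflex field is $\QQ$. Only the Hecke operators of $\Sp_8$ are used.

\begin{theorem}[Galois conjugation does not preserve cuspidality]\label{thm:A}
Put $c=\chi\Ad(g)\oplus1\oplus\chi[5]$.
\begin{itemize}
\item[(a)] There is a cuspidal representation $\pi$ of $\Sp_8(\bfA_F)$ with $c(\pi)=c$ which contributes to $H^2_\cusp(\cE)$. Here $\cE$ has weight $(3,3,3,3)$ at $v_1$ and weight $(4,2,2,2)$ at all other real places.
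\item[(b)] There is no cuspidal representation $\pi'$ of $\Sp_8(\bfA_F)$ with $c(\pi')=\sigma(c)$.
\end{itemize}
\end{theorem}

\begin{corollary}
At sufficiently small level, $\sigma$ does not map $H^2_\cusp(\cE)$ into $H^2_\cusp({}^\sigma\cE)$. The family $\sigma(c)$ occurs in the residual spectrum.
\end{corollary}

\begin{proof}
By (a) and (C1), the family $\sigma(c)$ occurs in the interior cohomology of ${}^\sigma\cE$. By (C4) it occurs in the discrete spectrum. Now apply (b).
\end{proof}

\subsection{Construction of the cusp form}

\begin{proof}[Proof of Theorem \ref{thm:A} (a)]
The space $V=\langle1,1,1,\delta\rangle$ is anisotropic and has character $\chi$. It has signature $(3,1)$ at $v_2$ and is positive definite at the other real places. The adjoint group of $\SO(V)$ is $\res_{E/F}(B^\times/E^\times)$, where $B$ is the algebra of Hamilton quaternions over $E$. By the choice of $\delta$, this algebra ramifies exactly at the real places of $E$.

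Pull the Jacquet--Langlands transfer of $g_E$ back to $\SO(V)$. Let $\tau$ be an automorphic representation of $\Oo(V)$ whose restriction contains a constituent of this pullback. Its Satake parameters are the Asai parameters of $g_E$, so
\[
c(\tau)=\Ad(g)\oplus\chi .
\]

Write $\mathcal H_\ell$ for the harmonic polynomials of degree $\ell$. The restriction of $\tau_v$ to $\SO(V_v)$ is trivial for $v=v_1$, and it is $\mathcal H_2$ for real $v\neq v_1,v_2$. At $v_2$ it is a principal series of $\PGL_2(\CC)$ with $\SO(3)$-types $\mathcal H_\ell$, $\ell\geq3$, on which $-1$ acts trivially. Each of these has two extensions to $\Oo(V_v)$. After twisting by a sign character, which may involve one finite place, we can assume that $\tau_{v_1}=\det$, that $\tau_v=\mathcal H_2$ for real $v\neq v_1,v_2$, and that $\tau_{v_2}$ contains the $\Oo(3)\times\Oo(1)$-type
\begin{equation}\label{eq:Ktype}
(\mathcal H_3\otimes\det)\boxtimes\mathbf 1.
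\end{equation}

Let $\pi$ be the lift of $\tau$ to $\Sp_8$. If $x\in V^4$ is a basis with Gram matrix $T$, the $T$-th Fourier coefficient of $\theta(f,\varphi)$ at the identity is $\int_{\Oo(V)(\bfA_F)}\varphi(h^{-1}x)f(h)\,dh$. This is non-zero for suitable $\varphi$. On the other hand, any three vectors in $V_{v_1}$ are fixed by a reflection. Hence $\det$ does not occur in the functions on $V_{v_1}^3$, and the lift of $\tau$ to $\Sp_6$ vanishes. By (T1)--(T3), $\pi$ is irreducible and cuspidal, and $c(\pi)=c$. Its infinitesimal character is $(2,1,1,0)$ at $v_1$ and $(3,2,1,0)$ at the other real places. Up to the Weyl group these are $\kappa-(1,2,3,4)$ for the stated weights $\kappa$.

It remains to find the $K_\infty$-types required by (C3). By \cite{KV}, $\pi_v$ is a lowest weight module of type $(3,3,3,3)$ for $v=v_1$, and of type $(4,2,2,2)$ for real $v\neq v_1,v_2$. These places contribute in degree $0$.

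At $v_2$ we use the correspondence of joint harmonics \cite{How}. Every $\Oo(3)\times\Oo(1)$-type of $\tau_{v_2}$ has degree at least $3$, and the degree is even because $-1$ acts trivially. The type \eqref{eq:Ktype} belongs to the partition $(3,1)$, so it has the minimal degree $4$. Therefore $\pi_{v_2}$ contains the $\U(4)$-type
\[
(3,1,0,0)+(1,1,1,1)=(4,2,1,1).
\]
Let $u$ be a highest weight vector in it. Let $Z\in\liep^-$ be a vector of the highest weight $(0,0,0,-2)$.

We claim that $Zu\neq0$. Otherwise $Z$ acts locally nilpotently on $\pi_{v_2}$, because $u$ is a generator and $\operatorname{ad}Z$ is nilpotent. The same then holds for the $\U(4)$-conjugates of $Z$, which span the abelian algebra $\liep^-$. So $\pi$ is generated by a cusp form which is holomorphic at $v_2$. Being bounded, such a form has no Fourier coefficients which are indefinite at $v_2$. This contradicts the non-vanishing of the $T$-th coefficient.

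Thus $Zu$ is a highest weight vector of weight $(4,2,1,-1)=(4,2,2,2)+(0,0,-1,-3)$. The last summand is the highest weight of $\bigwedge^2\liep^-$. Hence $v_2$ contributes in degree $2$.
\end{proof}

\subsection{The conjugate system of Hecke eigenvalues}

\begin{lemma}\label{lem:sp6}
Let $V'$ be a quadratic space of dimension $4$, let $\tau'$ be a cuspidal representation of $\Oo(V')$, and let $s\in\Oo(V')(F)$ be a reflection. If $s$ has a non-zero fixed vector in every $\tau'_v$, then the lift of $\tau'$ to $\Sp_6$ is non-zero.
\end{lemma}

\begin{proof}
Let $x\in V'^3$ be a basis of the hyperplane $Y$ fixed by $s$. The triples with the same Gram matrix as $x$ form one closed orbit, with stabilizer $\mu_2=\{1,s\}$. The corresponding Fourier coefficient of $\theta(f,\varphi)$ is a non-zero multiple of
\[
\int_{\mu_2(\bfA_F)\backslash\Oo(V')(\bfA_F)}\varphi(h^{-1}x)\int_{\mu_2(\bfA_F)}f(uh)\,du\,dh .
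\]
It suffices to make the inner integral non-zero for one $h$.

By hypothesis there is an $f\neq0$ in $\tau'$ which is right invariant under $\mu_2(\bfA_F)$. It does not vanish on $\SO(V')(\bfA_F)$. The spinor norm of a ternary space over a $p$-adic field is surjective. Together with real approximation this gives
\[
\SO(V')(\bfA_F)=\SO(V')(F)\cdot\operatorname{im}\Spin(V')(\bfA_F)\cdot\SO(Y)(\bfA_{F,f}).
\]
The last factor commutes with $\mu_2$. After translating $f$ we may thus assume that it does not vanish on the image of $\Spin(V')(\bfA_F)$.

Let $w$ be a finite place where $V'$ is isotropic. Strong approximation yields an $h\in\SO(V')(F_w)$ with $f(h)\neq0$. Write $s=s_ws^w$, where $s^w$ is the component away from $w$. Then $f(s_wh)=f(shs^w)=f(h)$. Hence $f(uh)=f(h)$ for all $u\in\mu_2(\bfA_F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} (b)]
Suppose that $\pi'$ is cuspidal with $c(\pi')=\chi\Ad(g')\oplus1\oplus\chi[5]$. Then
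\[
L^S(s,\pi'\otimes\chi)=L^S(s,\Ad g')\,L^S(s,\chi)\prod_{j=-2}^2\zeta_F^S(s-j)
\]
has a pole at $s=3$. By (T4), $\pi'$ has a non-zero lift to some $\Oo(V')$ with $\dim V'=4$ and $\chi_{V'}=\chi$. It has no lift to a binary space, because $c(\pi')$ does not contain $\chi[7]$. By (T1)--(T3) there is a cuspidal representation $\tau'$ of $\Oo(V')$ with $c(\tau')=\Ad(g')\oplus\chi$ whose lift to $\Sp_8$ is $\overline{\pi'}$. By (T1) its lift to $\Sp_6$ vanishes. We show that this contradicts Lemma \ref{lem:sp6}.

The group $\Spin(V')$ is the norm one group of a quaternion algebra $B'$ over $E$. By (S), a constituent of the pullback of $\tau'$ to $\Spin(V')$ comes from a cuspidal representation $\Pi'$ of $B'^\times$. Let $t,1,t^{-1}$ be the eigenvalues of $\Ad(g')$ at an unramified place $v$. If $v$ splits in $E$, then $c(\tau')_v=\{t,1,1,t^{-1}\}$, and both adjoint parameters of $\Pi'$ above $v$ equal $\{t,1,t^{-1}\}$. If $v$ is inert, then $c(\tau')_v=\{t,1,-1,t^{-1}\}$, and the adjoint parameter is $\{t^2,1,t^{-2}\}$. So $\Pi'$ is not a character, and by (S) its Jacquet--Langlands transfer is a twist of $g'_E$.

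The algebra $B'$ splits above each place which does not split in $E$, since $V'$ is isotropic there. It also splits above the remaining finite places, since $g'$ is unramified there. The real places of $E$ do not lie above $v_2$, so $g'_E$ has weight $4$ at all of them. It follows that each $\Spin(V'_v)$ is $\SL_2(E\otimes F_v)$ or $\SU(2)^2$, and that no local component of $\Pi'$ is one-dimensional. In particular $\Spin(V'_v)$ acts non-trivially on $\tau'_v$.

Assume that a reflection $s$ acts on some $\tau'_v$ by $-1$. The kernel of $\Spin(V'_v)$ on $\tau'_v$ then contains all elements $shs^{-1}h^{-1}$. So it is a non-central normal subgroup, and it is stable under $s$. If there are two simple factors, $s$ interchanges them. Hence the kernel is the whole group, which we have just excluded. Therefore the hypothesis of Lemma \ref{lem:sp6} holds.
\end{proof}

\section{Theta lifts of forms of weight one}\label{sec:weightone}

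\subsection{Setup}\label{sec:setup}

From now on $F=\QQ(\sqrt D)$ is real quadratic with character $\chi_F$, and $n\geq6$ is even. Let $U$ be a quadratic space over $\QQ$ of signature $(n,2)$ and put $V=U\otimes F$. We assume that $\eta:=\chi_V$ is non-trivial. Diagonalize $U$ and multiply one positive coefficient by $D$. This gives a second $\QQ$-form $U'$ of $V$, with the same negative plane and with $\chi_{U'}=\chi_U\chi_F$.

Splitting off hyperbolic planes we obtain spaces $V=V_0\supset V_1\supset V_2$ of signatures $(n-i,2-i)$ at both real places.

Let $X$ be a Shimura variety for $\res_{F/\QQ}\SO(V)$, with $K_\infty=(\SO(n)\times\SO(2))^2$. It has dimension $2n$. Let $\cL_1,\cL_2$ be the tautological isotropic line bundles of the two real places, and put
\[
\cL=(\cL_1\otimes\cL_2)^{n/2},\qquad\text{so that}\quad\cL^2\cong\Omega_X^{2n}.
\]
The infinitesimal character in (C3) is $(\frac n2-1,\dots,1,0,0)$ at both places.

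Fix an odd Artin representation $\rho\colon\Gal(\Qb/\QQ)\to\GL_2(\CC)$ with projective image $A_4$. For example, take a lift of the projective representation attached to $x^4+8x+12$. Put $A=\Ad\rho$. Since $A_4$ has no subgroup of index $2$, the image of $A$ does not shrink over a multiquadratic field. By Langlands \cite{Lan} the restriction of $\rho$ to $F$ belongs to a cuspidal representation $\Pi$ of $\GL_2(\bfA_F)$. Let $\mathcal A$ be the space of restrictions of its forms to $\SL_2(\bfA_F)$. We study the family
\begin{equation}\label{eq:c}
c=\eta A\oplus[n-1].
\end{equation}

We write $D_k^+$ for the $\mathfrak{sl}_2$-module of lowest weight $k$ and $D_k^-$ for its dual. The archimedean components of an irreducible $\xi\subseteq\mathcal A$ are $D_1^+$ or $D_1^-$. Let $\cF\subseteq\mathcal A$ be the subspace of weight $(1,1)$. It consists of holomorphic Hilbert modular forms.

\subsection{Cusp forms with Satake family $c$}

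\begin{lemma}\label{lem:classification}
Let $\tau$ be a cuspidal representation of $\SO(V_i)$, $0\leq i\leq2$, with
\[
c(\tau)=\eta A\oplus\bigoplus_{j\in J}|\cdot|^j
\]
for a set of integers $J=-J$. Then every form in $\tau$ is a sum of restrictions of forms in cuspidal lifts of irreducible $\xi\subseteq\mathcal A$. In particular, $\tau$ has singular infinitesimal character.
\end{lemma}

\begin{proof}
Every form in $\tau$ is a sum of restrictions of forms in cuspidal representations $\widetilde\tau$ of $\Oo(V_i)$ with the same Satake family. Let $\dim V_i=2r$ and $j_0=\max J$. As $J$ has $2r-3$ elements, $j_0\geq r-2$. Unitarity gives $j_0\leq r-1$. The function $L^S(s,\widetilde\tau)$ has a pole at $j_0+1$.

The family $c(\tau)$ is not that of the trivial representation, so no twist of $\widetilde\tau$ by a sign character lifts to $\Sp_0$. By (T5) and (T1), $j_0=r-2$ and some twist has a non-zero cuspidal lift to $\SL_2$. By (T2), a twist of $\widetilde\tau$ is the lift of a cuspidal representation $\xi$ of $\SL_2$. By (T3) we have $c(\xi)=A$, hence $\xi\subseteq\mathcal A$ by (S). Again by (T3), the infinitesimal character is $(r-2,\dots,1,0,0)$.
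\end{proof}

We recall the archimedean Weil representation, cf.\ \cite{KV}. Consider the space of polynomials times the Gaussian on $\RR^{n,2}$. Its part of $\SO(2)$-weight $\pm b$, for $b\geq0$, is
\begin{equation}\label{eq:fock}
\bigoplus_{a\geq0}\mathcal H_a\boxtimes\bigl(D^+_{n/2+a}\otimes D^-_{b+1}\bigr)
\end{equation}
as a module for $\SO(n)\times\mathfrak{sl}_2$. Each tensor product is generated by the product of the two extreme vectors, which has weight $\frac n2+a-b-1$. Let $\varphi^\pm$ be these generators for $a=0$ and $\SO(2)$-weight $\pm\frac n2$, normalized so that $\varphi^-=\overline{\varphi^+}$. Both have weight $-1$.

\begin{proposition}[Criterion for cuspidality]\label{prop:cuspidality}
Let $\xi\subseteq\mathcal A$ be irreducible. Its lift to $\Oo(V)$ is cuspidal if and only if $\xi_v\cong D_1^+$ for at least one real place $v$.
\end{proposition}

\begin{proof}
By (T1) we must decide when the lift to $\Oo(V_1)$ vanishes. The analogue of \eqref{eq:fock} for $\RR^{n-1,1}$ is a sum of modules $D^+_{(n-1)/2+a}\otimes D^-_{1/2+b}$ with $b\in\{0,1\}$. Their generators have weight at least $\frac n2-2>0$, so they admit no invariant pairing with $D_1^+$. This proves sufficiency.

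Now let $\xi_v\cong D_1^-$ at both places. Then some $f\in\xi$ has a non-zero Fourier coefficient $f_{-\nu}$ with $\nu$ totally positive. As $\dim V_2\geq4$, there is an $x\in V_2$ with $\frac12(x,x)=\nu$. Use the mixed model $\mathcal S(V_2(\bfA_F))\otimes\mathcal S(\bfA_F^2)$ for $V_1$. The unipotent radical of the proper parabolic subgroup of $\Oo(V_1)$ is $V_2$, and the Fourier coefficient of $\theta(f,\varphi_1\otimes\varphi_2)$ indexed by $x$ unfolds to
\[
\int_{N(\bfA_F)\backslash\SL_2(\bfA_F)}f_{-\nu}(g)\,\bigl(\omega(g)\varphi_1\bigr)(x)\,\varphi_2\bigl((0,1)g\bigr)\,dg ,
\]
where $N$ is the upper unipotent subgroup. The integral converges absolutely. The map $g\mapsto(0,1)g$ is injective on the domain of integration, and $\varphi_2$ is arbitrary. Hence the integral does not vanish identically.
\end{proof}

\subsection{Cuspidal and boundary cohomology}

Let $\cM$ be the space of cusp forms on $\SO(V)$ of level $K_f$ and Satake family $c$ which are invariant under $\SO(n)^2$ and have weight $(\frac n2,-\frac n2)$ under $\SO(2)^2$. The family $c$ is stable under complex conjugation, so $\overline{\cM}$ is the analogous space of weight $(-\frac n2,\frac n2)$.

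\begin{proposition}\label{prop:cuspidalcohomology}
We have $H^n_\cusp(\cL)[c]=\cM\oplus\overline{\cM}$. The two summands consist of forms of degrees $(0,n)$ and $(n,0)$ with respect to the two real places. The space $\cM$ is spanned by the lifts
\begin{equation}\label{eq:lifts}
\theta(f,\varphi^+\otimes\varphi^-\otimes\varphi_f),\qquad f\in\cF,\quad\varphi_f\in\mathcal S(V(\bfA_{F,f}))^{K_f}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:classification} and Proposition \ref{prop:cuspidality}, the cusp forms with family $c$ are spanned by the lifts of those $\xi\subseteq\mathcal A$ which have a component $\xi_v\cong D_1^+$. They have the infinitesimal character required in (C3).

A summand of \eqref{eq:fock} can pair with $D_1^+$ only if its generator has negative weight, which forces $b\geq\frac n2$. A cochain of degree $q$ at $v$ requires the $\SO(2)$-weight $\frac n2-q$. So $q=0$ or $q=n$, and the degree at the other place is $n-q$. In these degrees $\bigwedge^q\liep^-$ is trivial on $\SO(n)$. This proves the first two assertions.

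The part of the archimedean Weil representation with the $K_\infty$-type of $\cM$ is generated by $\varphi^+\otimes\varphi^-$ under $\mathfrak{sl}_2\times\mathfrak{sl}_2$. Moving differential operators onto $f$, we may take this vector as the archimedean Schwartz function. Then only the component of $f$ of weight $(1,1)$ contributes.
\end{proof}

\begin{proposition}\label{prop:boundary}
The map $H^n(\cL^\sub)[c]\to H^n(\cL^\can)[c]$ is an isomorphism.
\end{proposition}

\begin{proof}
We show that $c$ does not occur in the cohomology of $\cL^\can/\cL^\sub$. By Harris and Zucker \cite[\S3.2]{HZ}, this cohomology is the abutment of a Hecke equivariant spectral sequence whose terms are induced from proper rational parabolic subgroups. The inducing modules are built from the coherent cohomology of the Hermitian part of the Levi subgroup and the Betti cohomology, with algebraic coefficients, of its linear part. The group $\SO(V_1)$ lies in the linear part, and $\SO(V_2)$ is compact at infinity. We apply Franke's theorem \cite{Fra} to $\SO(V_1)$ and pass to the cuspidal support. An occurrence of $c$ then gives
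\[
c=\mu\oplus c(\tau)\oplus\mu^\vee .
\]
Here $i\in\{1,2\}$, $\mu$ is a family for $\GL_i$ whose determinant is a Hecke character, and $\tau$ is a cuspidal representation of $\SO(V_i)$ with {\em regular} infinitesimal character.

If $i=2$, unitarity bounds the eigenvalues of $c(\tau)_v$ by $q_v^{n/2-2}$. So $\mu_v$ contains $q_v^{n/2-1}$ or its inverse. The absolute value of $\det\mu$ decides which, independently of $v$. Hence in both cases $\mu$ is a sum of Hecke characters.

Suppose that one of them, say $\lambda$, is unitary. Then $\lambda\oplus\lambda^{-1}$ is contained in $\eta A\oplus1$ at almost all places. So $\lambda$ has finite order, and by Chebotarev's theorem the inclusion of eigenvalues holds for every element of $\Gal(\Qb/F)$. Choose $\gamma$ with $\eta(\gamma)=-1$ and $A(\gamma)=1$. The eigenvalues of $\eta A\oplus1$ are then $-1,-1,-1,1$, whence $\lambda(\gamma)=-1$. Choose a commutator $\gamma'$ with $A(\gamma')$ of order $2$. At $\gamma\gamma'$ the eigenvalues are $-1,1,1,1$, whereas $\lambda(\gamma\gamma')=-1$. This is impossible.

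Therefore $\mu$ is a sum of characters $|\cdot|^j$ with $j\neq0$, and Lemma \ref{lem:classification} applies to $\tau$. This contradicts regularity.
\end{proof}

\section{Periods}\label{sec:periods}

We compute periods over $\QQ$-forms and Petersson products at the same time. Let $k$ be a field, $L$ a quadratic $k$-algebra and $W$ a quadratic space over $k$, as in one of the following cases:
\begin{itemize}
\item[(I)] $k=\QQ$, $L=F$, $W\in\{U,U'\}$, and $\cF_L=\cF$;
\item[(II)] $k=F$, $L=F\times F$, $W=V$, and $\cF_L=\cF\otimes\cF$.
\end{itemize}
Put $d=[k:\QQ]$ and let $\varepsilon$ be the character of $L/k$. We write $L_k$ for $L$-functions over $k$ without archimedean factors. Fix $\vartheta\in L^\times$ of trace zero. Let $H\cong\SL_{2/k}$ be the stabilizer in $\res_{L/k}\SL_2$ of
\[
\Lambda=k\,(1,0)\oplus k\,(0,\vartheta)\subseteq L^2 .
\]
At a split place $H$ consists of the pairs $(h,h^\dagger)$, where $\dagger$ is conjugation by $\operatorname{diag}(1,-1)$.

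We normalize the Haar measure on $\SL_2(\RR)$ so that $\SL_2(\ZZ)$ has covolume $1$. At finite places maximal compact subgroups have volume $1$. Then $[H]$ has rational volume \cite{Hard}. On $[\SO(W)]$ we use the invariant probability measure.

\subsection{Periods of Hilbert modular forms}

The Fourier coefficients of $f\in\cF_L$ are the values, at totally positive $\nu\in L$, of a function $a$ on $\bfA_{L,f}^\times$. It lies in $|\cdot|^{-1/2}$ times the Kirillov model of $\Pi_f$, respectively of $\Pi_f\otimes\Pi_f$. Call $f$ {\em algebraic} if $a$ can be chosen with values in $\Qb$. As $\Pi_f$ is defined over $\Qb$, uniqueness of Whittaker models shows that the algebraic forms span $\cF_L$ and are stable under $\SL_2(\bfA_{L,f})$. Put
\[
\cQ(f)=\int_{[H]}f(h)\,dh .
\]
The next lemma is a form of the residue formulas of Asai \cite{Asa} and of Rankin and Selberg.

\begin{lemma}\label{lem:asai}
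The values of $\cQ$ on algebraic forms make up the line $\Qb\cdot\pi^{-3d}L_k(1,A\varepsilon)$. As a functional on the Kirillov model, $\cQ$ transforms under $\GL(\Lambda)(\bfA_{k,f})$ by the character $(\varepsilon\det\rho)\circ\det$.
\end{lemma}

\begin{proof}
Write $N$ for the norm of $k/\QQ$. The restriction of $f$ to $H$ is the function $N(y)f(z,-\overline z)$ on a product of $d$ upper half planes. Its constant term is
\[
N(y)\sum_{\nu\in k,\ \nu\gg0}a(\nu)\,e^{-4\pi\tr(\nu y)}.
\]
Let $\mathfrak u$ be a subgroup of finite index in the totally positive units of $k$ which fixes $a$. Integration against $N(y)^{s-2}dy$ over $\RR_{>0}^d/\mathfrak u$ gives
\[
(4\pi)^{-ds}\,\Gamma(s)^d\sum_{\nu\bmod\mathfrak u}a(\nu)N(\nu)^{-s}.
\]
By the Rankin--Selberg method, the residue at $s=1$ is a non-zero rational multiple of $R_k\,\cQ(f)$, where $R_k$ is the regulator.

Up to a rational factor, the Dirichlet series is a finite sum of integrals $\int_{\bfA_{k,f}^\times}a(t)\lambda^{-1}(t)|t|^sd^\times t$, where $\lambda$ runs through Hecke characters of finite order. Put $\lambda'=\lambda^{-1}\det\rho$. Outside a finite set $S$ of places such an integral has the Euler product
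\[
L_k^S(s,A\lambda')\,L_k^S(s,\varepsilon\lambda')\,L_k^S(2s,\lambda'^2)^{-1}.
\]
Near $0$, the components of $a$ at $S$ are $\Qb$-linear combinations of characters of finite order times powers of the valuation. So the integral over $S$ converges near $s=1$ and has an algebraic value there. It is non-zero for suitable $a$.

As $A$ is irreducible, only $\lambda'=\varepsilon$ gives a pole. Its residue lies in $\Qb\cdot R_kL_k(1,A\varepsilon)/\zeta_k(2)$, and $\zeta_k(2)\sim\pi^{2d}$. This proves the first assertion. It also shows that $\operatorname{diag}(t,1)$ acts on $\cQ$ by $\lambda(t)$, with $\lambda=\varepsilon\det\rho$. These elements and $H$ generate $\GL(\Lambda)$.
\end{proof}

\subsection{Periods of theta lifts}

Let $m$ be the matrix coefficient of a unit vector of lowest weight in $D_1^+$, and put
\[
Z_\infty=\int_{\SL_2(\RR)}\langle\omega(g)\varphi^+,\varphi^+\rangle\,m(g)\,dg .
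\]
The integrand is bi-invariant under $\SO(2)$. By \eqref{eq:fock} its value at $\operatorname{diag}(e^t,e^{-t})$ is $\|\varphi^+\|^2(\cosh t)^{-n-2}$. Hence $0<Z_\infty<\infty$.

\begin{definition}[Algebraic data]
A pair $(f,\varphi)$, with $f\in\cF_L$ and $\varphi=\varphi_\infty\otimes\varphi_f\in\mathcal S(W(\bfA_L))$, is {\em algebraic} if $f$ is algebraic, $\varphi_f$ has values in $\Qb$, and $\varphi_\infty$ is $\varphi^+\otimes\varphi^-$ or $\varphi^-\otimes\varphi^+$ above each real place of $k$.
\end{definition}

\begin{proposition}\label{prop:periods}
For algebraic data, the integrals $\int_{[\SO(W)]}\theta(f,\varphi)$ span the line $\Qb\cdot\Omega(W)$, where
\[
\Omega(W)=\bigl(\pi^{-3}Z_\infty\bigr)^d\;\frac{L_k(1,A\varepsilon)\,L_k(\frac n2,A\varepsilon\chi_W)}{\zeta_k(n)\,L_k(\frac n2+1,\chi_W)}\;\in\;\RR^\times .
\]
\end{proposition}

\begin{remark}
Case (II) is an instance of Rallis's inner product formula. The proof is the doubling method of \cite{PSR}, with $k\times k$ replaced by $L$.
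\end{remark}

\begin{proof}
{\em Unfolding.} The form $\tr_{L/k}\det$ makes $L^2$ a symplectic $k$-space and embeds $\SL_2(L)$ into $\Sp_4(k)$. Since $\dim W>6$, Weil's formula \cite{Wei} applies. It identifies the integral of the theta kernel over $[\SO(W)]$ with the absolutely convergent Siegel Eisenstein series of the section $\Phi(g)=\omega(g)\varphi(0)$. In this range the integrals over $\SO(W)$ and $\Oo(W)$ agree.

The group $\SL_2(L)$ has two orbits on Lagrangian $k$-subspaces. The closed orbit consists of the $L$-lines, and it contributes zero because $f$ is cuspidal. Any other Lagrangian has a basis of determinant $\vartheta$, so it lies in the orbit of $\Lambda$. The same description holds locally. We obtain
\begin{equation}\label{eq:unfolded}
\int_{[\SO(W)]}\theta(f,\varphi)=\int_{H(\bfA_k)\backslash\SL_2(\bfA_L)}\Psi(g)\,\cQ(gf)\,dg,
\end{equation}
where $\Psi(g)=\int_{W(\bfA_k)}\omega(g)\varphi(x)\,dx$ is the restriction of $\Phi$ to the open orbit, and $dx$ is self-dual. We may assume that $\varphi$ is a pure tensor.

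\smallskip
{\em Real places.} An $H(\RR)$-invariant functional on $D_1^+\otimes D_1^+$ is unique up to scalars. Therefore $\cQ((g,1)f)=m(g)\cQ(f)$ for $g\in\SL_2(\RR)$, and each real place of $k$ contributes the factor $Z_\infty$.

\smallskip
{\em Unramified places.} Let $S$ be a finite set of finite places of $k$ outside of which all data are unramified and $2\vartheta$ is a unit. Let $w\notin S$, with uniformizer $\varpi$ and $q=q_w$. Write $\varepsilon$ for $\varepsilon(\varpi)$, let $t,1,t^{-1}$ be the eigenvalues of $A$ at $w$, and put $x=\chi_W(\varpi)q^{-n/2}$.

The elements $n_j=\left(\begin{smallmatrix}1&\varpi^{-j}\\0&1\end{smallmatrix}\right)$, $j\geq0$, represent $H(k_w)\backslash\SL_2(L_w)/\SL_2(\OO_{L,w})$. The double coset of $n_j$ has measure $1$ for $j=0$ and $q^{2j}(1+\varepsilon/q)$ for $j\geq1$. For $\varepsilon=1$ this is the Cartan decomposition. For $\varepsilon=-1$, the index $j$ is the distance of a vertex in the tree of $L_w$ from the subtree of $H$, and $(q^2-q)q^{2j-2}$ such vertices lie over each vertex of the subtree. A Gauss sum gives
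\[
\Psi_w(n_j)=\int_{W(\OO_w)}\psi\bigl(\varpi^{-j}(y,y)\bigr)\,dy=(x/q)^j .
\]

Put $b=\varepsilon(t+t^{-1})$. We claim that $\cQ(n_jf)=q^{-j}e_j\cQ(f)$, where
\begin{equation}\label{eq:recursion}
e_0=1,\qquad(q+\varepsilon)e_1=qb+\varepsilon q-1,\qquad e_{j+1}=be_j-e_{j-1}\quad(j\geq1).
\end{equation}
For $\varepsilon=1$ these are the relations for the zonal spherical function. For $\varepsilon=-1$, twist $\Pi_w$ by an unramified character so that the character in Lemma \ref{lem:asai} becomes trivial. Then $\cQ$ defines a function on the tree of $L_w$ whose value $\gamma_j$ depends only on $j$. It is an eigenfunction of the adjacency operator with eigenvalue $qb$. Thus $(q+1)\gamma_0+(q^2-q)\gamma_1=qb\gamma_0$ and $\gamma_{j-1}+q^2\gamma_{j+1}=qb\gamma_j$, which is \eqref{eq:recursion}.

Summing the series, we find that $w$ contributes
\[
1+\Bigl(1+\frac\varepsilon q\Bigr)\sum_{j\geq1}e_jx^j
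=\frac{(1-x^2)(1-x/q)}{(1-\varepsilon tx)(1-\varepsilon x)(1-\varepsilon t^{-1}x)} .
\]
This is the Euler factor of $L_k(\frac n2,A\varepsilon\chi_W)\,\zeta_k(n)^{-1}L_k(\frac n2+1,\chi_W)^{-1}$.

\smallskip
{\em Places in $S$.} It remains to show that the integrals
\begin{equation}\label{eq:badplaces}
\int_{H(k_S)\backslash\SL_2(L_S)}\Psi_S(g)\,\cQ(gf)\,dg
\end{equation}
span the line of Lemma \ref{lem:asai}. Let $w\in S$. The restriction of $\Phi_w$ to the closed orbit lies in a principal series $J_w$ of $\SL_2(L_w)$ of normalized exponent $\frac n2\geq3$. It has no constituent in common with $\mathcal A$, whose local components are tempered and finite in number.

Fix a compact open subgroup of $\SL_2(L_w)$ which fixes $f$ and $\varphi$. Its Hecke algebra over $\Qb$ therefore contains an element $T$ which kills $J_w$ and whose transpose fixes $f$. Replacing $\varphi$ by $\omega(T)\varphi$ preserves both $\theta(f,\varphi)$ and algebraicity. Now $\Phi_w$ vanishes on the closed orbit, so $\Psi_w$ has compact support modulo $H(k_w)$. After doing this for all $w\in S$, \eqref{eq:badplaces} is a finite $\Qb$-linear combination of values of $\cQ$ on algebraic forms.

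Finally, $\Phi_w$ lies in the degenerate principal series of $\Sp_4(k_w)$ at $s=\frac{n-1}2>\frac32$, which is irreducible \cite{KR92}. So every section comes from some $\varphi_w$. We may thus choose $\Psi_S$ to be the characteristic function of a small neighbourhood of the base point. Then \eqref{eq:badplaces} is a non-zero multiple of $\cQ(f)$. By linearity it is non-zero for some algebraic data.
\end{proof}

\begin{corollary}\label{cor:transcendence}
The number $\Omega(U)\,\Omega(U')/\Omega(V)$ is transcendental.
\end{corollary}

\begin{proof}
An $L$-function over $F$ of a representation coming from $\QQ$ is the product of the $L$-function over $\QQ$ and its twist by $\chi_F$. Since $\chi_{U'}=\chi_U\chi_F$, we get
\[
\frac{\Omega(U)\,\Omega(U')}{\Omega(V)}=\frac{L(1,A\chi_F)}{L(1,A)}\cdot\frac{L(n,\chi_F)}{\zeta(n)} .
\]
The second factor is algebraic and non-zero, because $n$ and $\chi_F$ are even.

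The representation $A$ is induced from a quadratic character $\beta$ of a cyclic cubic field $C$. As $\rho$ is odd, $\beta$ is trivial at exactly one real place of $C$. The same holds for $\beta\chi_F$, at the same place. Let $C_1\neq C_2$ be the corresponding quadratic extensions of $C$, embedded into $\RR$ above this place. In each of them the units of relative norm $1$ have rank one. Choose such a unit $u_i>1$ in $C_i$. The class number formula gives
\[
L(1,A)\sim\pi^2\log u_1,\qquad L(1,A\chi_F)\sim\pi^2\log u_2 .
\]
A common power of $u_1$ and $u_2$ lies in $C_1\cap C_2=C$ and has relative norm $1$, so it equals $1$. Hence $\log u_2/\log u_1$ is irrational. By the Gelfond--Schneider theorem it is transcendental.
\end{proof}

\section{Rational structures on cuspidal coherent cohomology}\label{sec:B}

\subsection{Non-rationality over $\Qb$}

\begin{theorem}[Cuspidal cohomology is not defined over $\Qb$]\label{thm:B}
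Let $F$ be a real quadratic field and $n\geq6$ even. Let $U$ be a quadratic space over $\QQ$ of signature $(n,2)$ such that $V=U\otimes F$ has non-trivial character $\chi_V$. Let $X$ and $\cL$ be as in section \ref{sec:setup}. Then for every sufficiently small level $K_f$ the subspace
\[
H^n_\cusp(\cL)\;\subseteq\;H^n(\cL^\can)
\]
is not defined over $\Qb$. The same holds with $\cL^\sub$ in place of $\cL^\can$.
\end{theorem}

\begin{proof}
Put $\mathcal C=H^n_\cusp(\cL)[c]$. The eigenvalues in \eqref{eq:c} are algebraic. If either assertion fails, then Proposition \ref{prop:boundary} shows that $\mathcal C\subseteq H^n(\cL^\sub)$ is defined over $\Qb$. We assume this from now on.

Since $\cL^2\cong\Omega_X^{2n}$, cup product and trace define a bilinear form $B$ on $H^n(\cL^\sub)$. It is symmetric because $n$ is even. For $W\in\{U,U'\}$ let $Y_W\to X$ be the Shimura variety of $\SO(W)$ at the induced level. It has dimension $n$, and $\cL$ pulls back to its canonical bundle. Pullback and trace define a functional $\ell_W$ on $H^n(\cL^\sub)$. By (C1), $B$ and $\ell_W$ are defined over $\Qb$.

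For $\phi\in\cM$ let $\alpha_\phi,\beta_\phi\in\mathcal C$ be the classes attached to $\phi$ and $\overline\phi$ by Proposition \ref{prop:cuspidalcohomology}. Put
\[
P_W(\phi)=\int_{[\SO(W)]}\phi,\qquad\langle\phi,\phi'\rangle=\int_{[\SO(V)]}\phi\,\overline{\phi'} .
\]
Both $\cM$ and $\overline{\cM}$ are isotropic for $B$, for reasons of degree. Let $\nu$ be the left invariant $(n,0)$-form on $\SO(n,2)$ which corresponds to the $n$-th power of the chosen frame of the tautological bundle. Then $\alpha_\phi$ restricts to $\phi\,\nu\wedge\overline\nu$ on $Y_W$, and $\alpha_\phi\wedge\beta_{\phi'}$ is $\pm\phi\overline{\phi'}$ times the product of two copies of $\nu\wedge\overline\nu$. By (C2), up to signs which do not depend on the forms,
\begin{gather*}
B(\alpha_\phi,\beta_{\phi'})=\vol(X)\,\langle\phi,\phi'\rangle,\\
\ell_W(\alpha_\phi)=\vol(Y_W)\,P_W(\phi),\qquad\ell_W(\beta_\phi)=\vol(Y_W)\,\overline{P_W(\phi)} .
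\end{gather*}
Here the measure on $Y_W$ is $(2\pi)^{-n}|\nu\wedge\overline\nu|$, and the measure on $X$ is locally its square. The ratio $\vol(Y_W)^2/\vol(X)$ does not change if we pass to the Euler--Poincar\'e measure. So it is rational by the Gauss--Bonnet formula \cite{Hard}.

In particular $B$ is non-degenerate on $\mathcal C$. Let $I_W$ be the value of the dual quadratic form on $\ell_W|_{\mathcal C}$. By our assumption $I_W\in\Qb$. For any orthogonal basis $(\phi_i)$ of $\cM$ we have
\begin{equation}\label{eq:selfintersection}
I_W=\pm\,2\,\frac{\vol(Y_W)^2}{\vol(X)}\sum_i\frac{|P_W(\phi_i)|^2}{\langle\phi_i,\phi_i\rangle}.
\end{equation}

Let $\cM_{\Qb}$ be the $\Qb$-span of the lifts \eqref{eq:lifts} of algebraic data. It spans $\cM$ over $\CC$. The complex conjugate of $\theta(f,\varphi)$ is $\theta(f^*,\overline\varphi)$, where $f^*(g)=\overline{f(g^\dagger)}$. The form $f^*$ has the conjugate Fourier coefficients. It lies in $\cF$ and is algebraic if $f$ is, because $\overline\Pi$ is a twist of $\Pi$ by a character of finite order. Hence case (II) of Proposition \ref{prop:periods} shows that $\langle\cdot,\cdot\rangle$ takes values in $\Qb\cdot\Omega(V)$ on $\cM_{\Qb}$. By orthogonalization we may choose the $\phi_i$ in $\cM_{\Qb}$.

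Case (I) of the same proposition gives $P_W(\phi_i)\in\Qb\cdot\Omega(W)$. It also shows that, for all sufficiently small $K_f$, neither $P_U$ nor $P_{U'}$ vanishes on $\cM$. The sum in \eqref{eq:selfintersection} is then positive, so $I_W\sim\Omega(W)^2/\Omega(V)$. We conclude that
\[
I_U\,I_{U'}\;\sim\;\left(\frac{\Omega(U)\,\Omega(U')}{\Omega(V)}\right)^2 .
\]
The left hand side is algebraic, whereas the right hand side is transcendental by Corollary \ref{cor:transcendence}. This contradiction completes the proof.
\end{proof}

\begin{corollary}
In the situation of Theorem \ref{thm:B}, interior cohomology in degree $n$ is strictly larger than cuspidal cohomology. There is no $\Qb$-structure on the harmonic cusp forms for which their embedding into coherent cohomology is defined over $\Qb$.
\end{corollary}

\begin{proof}
Interior cohomology is defined over $\Qb$, and so is the image of any map defined over $\Qb$.
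\end{proof}

\begin{remark}[Relation to the motivic action]
The following interpretation is conjectural and was not used above. In the spirit of \cite{Hor,Oh}, one expects $H^n(\cL^\can)[c]$ to be the tensor product of two planes of motivic origin, one of which comes from units. Each plane has a complex basis indexed by the real places of $F$, and the cusp forms span the two products in which the same place occurs twice. The other two products are residual. The rational structures differ from these bases by regulator matrices, and this would explain the quotient $\log u_2/\log u_1$ found in Corollary \ref{cor:transcendence}.
\end{remark}

\end{document}
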